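\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[1]
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{remark}\newtheorem*{remark}{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[2]{\left\|#1\right\|_{#2}}
\newcommand{\col}[3]{\langle #1,#2\rangle_{#3}}
\begin{document}

\title{\Large\bfseries Non-uniqueness of solutions to the one-dimensional\\[3pt]
hard-sphere Boltzmann equation\\[3pt]
with small mass and entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\hrule

\begin{abstract}
We consider the hard-sphere Boltzmann equation with velocities in $\R^3$ and one periodic space variable. The mass is the scaling-critical quantity in this geometry. We show that DiPerna--Lions solutions are nevertheless not unique for data of arbitrarily small mass, energy and entropy. More generally, any bounded datum with Gaussian decay, for instance a global Maxwellian, has arbitrarily small perturbations from which a continuum of solutions emerges, one branching off at each time of an interval $[0,T)$. The length of this interval does not depend on the size of the perturbation. On $[0,T]$ all these solutions have Gaussian moments and integrable collision terms, and they conserve mass, momentum and energy locally. We also show that uniform $L^1$ stability fails for bounded data of small mass. The proof spreads a chain reaction over infinitely many thin layers with widely separated speeds.
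\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We consider the Boltzmann equation for a gas of hard spheres whose state depends on a single space variable:
\begin{equation}\label{eq:B}
\partial_tf+v_1\partial_xf=Q^+(f,f)-f\,Lf,\qquad f(0)=f_0.
\end{equation}
Here $x\in\T=\R/\mathbb Z$, $v\in\R^3$, $f\ge0$, and
\[
Lf(v)=\int_{\R^3}|v-v_*|f(v_*)\,dv_*,\qquad
Q^+(f,g)(v)=\int_{\R^3}\int_{\mathbb S^2}|v-v_*|f(v')g(v_*')\,d\sigma\,dv_*.
\]
The measure $d\sigma$ is the uniform probability on $\mathbb S^2$, and
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=v+v_*-v'.
\]
Solutions of \eqref{eq:B} are the solutions of the equation on $\T^3$ that are independent of $x_2$ and $x_3$. With $d$ space variables, the symmetry
\[
f(t,x,v)\mapsto\lambda f(\lambda t,\lambda x,v)
\]
preserves the $L^d_x$ norm. Bounds on mass and entropy are therefore supercritical for $d=3$, whereas the mass is critical for $d=1$.

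DiPerna and Lions~\cite{DL89,DL91} constructed global solutions for all \emph{admissible} data, meaning that $f_0\ge0$ and $\iint f_0(1+|v|^2+|\log f_0|)<\infty$. Throughout, a \emph{solution} is a solution of \eqref{eq:B} in their sense. Thus $0\le f\in C([0,\infty);L^1(\T\times\R^3))$, both collision terms are locally integrable after division by $1+f$, and
\[
(\partial_t+v_1\partial_x)\log(1+f)=\frac{Q^+(f,f)-f\,Lf}{1+f}
\]
in distributions. Total mass and momentum are conserved, and for $t\ge0$,
\begin{equation}\label{eq:ineq}
\iint|v|^2f(t)\le\iint|v|^2f_0,\qquad
H(f(t))+\int_0^t\mathcal D(f(s))\,ds\le H(f_0).
\end{equation}
Here $H(f)=\iint f\log f$, and $\mathcal D(f)=\frac14\int|v-v_*|(f'f_*'-ff_*)\log\frac{f'f_*'}{ff_*}\,d\sigma\,dv_*\,dv\,dx$.

Uniqueness is classical for data that are bounded in $x$ and decay in $v$, for short times~\cite{KS} or near equilibrium~\cite{Ukai}. Lions~\cite{Lions} proved a weak--strong uniqueness theorem for renormalized solutions, and Qi~\cite{Qi} recently obtained well-posedness for a class of singular data. For the spatially homogeneous equation, Mischler and Wennberg~\cite{MW} proved uniqueness among solutions whose energy does not increase. Wennberg~\cite{Wennberg} showed that this restriction is needed.

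One space dimension has long been regarded as the most favorable inhomogeneous case. For discrete velocity models, the work of Tartar~\cite{Tartar}, Bony~\cite{Bony}, and Ha and Tzavaras~\cite{HT} gives, under structural assumptions, global solutions and $L^1$ stability for small mass. For continuous velocities, Arkeryd~\cite{Arkeryd} and Cercignani~\cite{Cercignani} constructed global solutions without renormalization. Biryuk, Craig and Panferov~\cite{BCP} obtained unique global strong solutions. These results use truncations or other conditions on the kernel that exclude hard spheres.

In the opposite direction, two recent preprints of OpenAI show that uniqueness fails for hard spheres on $\T^3$. There is an admissible datum with bounded velocity support and two renormalized solutions~\cite{O1}, and one can arrange that both satisfy the local conservation laws for all time~\cite{O2}. These statements concern the equation with three space variables. To our knowledge, uniqueness for \eqref{eq:B} has remained open, even for small mass.

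The idea of a cascade across scales comes from the Navier--Stokes equations. Coiculescu and Palasek~\cite{CP} obtained two smooth solutions with the same critical datum from a cascade that starts at infinite frequency. Chen, Liu and Yin~\cite{CLY} made the datum arbitrarily small in $\dot B^{-1}_{\infty,q}$, $q>2$, by sharing each step of the cascade among many widely separated frequencies. This also allowed them to add the cascade to any smooth background. A similar spreading over frequencies appears in the work of Fujii~\cite{Fujii}. Hou, Qin, Song and Zhang~\cite{HQSZ} constructed non-unique Leray--Hopf solutions in which a vanishing perturbation at the finest scale travels outward through an array of swirls.

We show here that uniqueness fails for \eqref{eq:B}, for arbitrarily small data and near every bounded background with Gaussian decay.

\subsection{Main results}

We measure perturbations $G\ge0$ by
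\[
\mathcal N(G)=\iint G\exp\Bigl(\tfrac1{10}\sqrt{\log_+G}\Bigr)\,dx\,dv.
\]
This quantity controls the mass and $\iint G(\log_+G)^N$ for every $N$.

\begin{theorem}[Non-uniqueness near a given datum]\label{thm:main}
Let $\alpha,A>0$, and let $F$ be an admissible datum with
\[
\int_{\R^3}e^{\alpha|v|^2}\norm{F(\cdot,v)}{L^\infty(\T)}\,dv\le A.
\]
Set $T=\sqrt\alpha/(256A)$. For every $\varepsilon>0$ there is $G\ge0$, supported in $\{|x|\le\varepsilon,\ |v|\le\varepsilon\}$ and with $\mathcal N(G)<\varepsilon$, such that the admissible datum $f_0=F+G$ has solutions $\bar f$ and $f^\tau$, $0\le\tau<T$, with the following properties.
\begin{enumerate}
\item[\rm(i)] We have $f^\tau=\bar f$ on $[0,\tau]$, and $f^\tau(t)\ne\bar f(t)$ along a sequence $t\downarrow\tau$. In particular, these solutions are pairwise distinct.
\item[\rm(ii)] Each of them satisfies
\begin{equation}\label{eq:class}
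\sup_{0\le t\le T}\iint e^{\alpha|v|^2/8}f(t)
+\int_0^T\!\!\iint e^{\alpha|v|^2/8}\bigl(Q^+(f,f)+f\,Lf\bigr)<\infty.
\end{equation}
On $[0,T]$ it solves \eqref{eq:B} in distributions and obeys the local conservation laws of mass, momentum and energy.
\end{enumerate}
\end{theorem}

\begin{theorem}[Instability for bounded data]\label{thm:instability}
Let $T,\varepsilon>0$. There are $\mu>0$, $t_*\in(0,T]$ and two sequences of bounded data $f_{0,n},\widetilde f_{0,n}\ge0$ with the following properties. All the data are supported in $\{|v|\le\varepsilon\}$, have mass at most $\mu$, and satisfy $\mathcal N<\varepsilon$. Their solutions $f_n,\widetilde f_n$ are unique on $[0,T]$, and
\[
\|f_{0,n}-\widetilde f_{0,n}\|_{L^1}\longrightarrow0,
\qquad
\|f_n(t_*)-\widetilde f_n(t_*)\|_{L^1}\ge\frac\mu{24}\quad\text{for all }n.
\]
\end{theorem}

\begin{remark}
For $F=0$, the time $T$ in Theorem~\ref{thm:main} is arbitrary. If $F$ is a global Maxwellian, the relative entropy of $f_0$ with respect to $F$ can be made arbitrarily small. The data with a continuum of solutions are dense among the admissible data in $L^1((1+|v|^2)\,dx\,dv)$. Our solutions also solve the equation on $\T^2$ and $\T^3$. Hence uniqueness fails for every positive number of space variables, while it holds in the homogeneous case~\cite{MW}.
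\end{remark}

\begin{remark}
The solutions are global, but we prove the local conservation laws only on $[0,T]$. In this respect the three-dimensional result~\cite{O2} is stronger. Our perturbation $G$ belongs to no $L^p$ with $p>1$, and we do not decide uniqueness in those spaces. The proof uses the hard-sphere kernel.
\end{remark}

\subsection{Main ideas}

Our construction is loosely inspired by the following principle from~\cite{CLY}. An interaction that would require a large critical norm at a single scale can be shared among many widely separated scales. The critical norm then becomes small, and the background can be treated perturbatively on a fixed time interval.

For \eqref{eq:B} the critical norm is the mass. A particle that crosses a layer of mass $m\ll1$ at a typical angle collides with probability of order $m$, which is too little for a chain reaction. We therefore separate the scales in \emph{velocity}. Suppose that the layer slides parallel to itself with speed $V$ and that the particle has speed $w\ll V$. The expected number of collisions is then at least of order $mV/w$. The layer is opaque to particles much slower than $mV$. Both products of such a collision have speed of order $V$, and the layer is almost transparent to them.

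We place on each side of $x=0$ a nearly monokinetic layer of mass $m_j$ and velocity $V_je_2$, at distance $V_j^2$, where
\[
m_j=(2/3)^j,\qquad V_{j+1}=m_jV_j/100,\qquad j\ge J.
\]
Left alone, these layers do not touch. This gives $\bar f$. If particles leave the $(j+1)$th pair of layers, nearly all of them collide in the $j$th pair, and their number nearly doubles. Since $2>m_j/m_{j+1}$, the reaction sustains itself. We start it by turning the velocity of the $n$th pair from $V_ne_2$ to $V_ne_1$ at time $\tau$. This change vanishes as $n\to\infty$, and the limit is $f^\tau$.

In~\cite{CP,CLY} consecutive scales cancel each other. Here all terms are nonnegative, so we use a vanishing seed instead, as in~\cite{HQSZ}. We claim no priority for seeded cascades as such, for either equation.

The main difficulty is to control all other collisions uniformly in $n$. We sort the particles into classes according to the fastest layer among their ancestors, and give the $j$th class the weight $e^{|v|^2/V_j^2}$. After a hard-sphere collision, $v_1'$ is uniformly distributed on an interval of length $|v-v_*|$. Angular averaging of this kind was used in~\cite{BCP}. It shows that the classes with index at least $j$ create a potential of size $O(j^2m_j)$. The unwanted collisions at step $j$ then number $O(j^5m_j^2)=o(m_j)$.

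Section~\ref{sec:layers} defines the layers and proves the uniform estimates. Section~\ref{sec:cascade} describes the evolution without and with a seed. Section~\ref{sec:proofs} passes to the limit. Appendix~\ref{app:DL} records the facts on renormalized solutions that we quote, and Appendix~\ref{app:estimates} proves the collision and transport estimates.

\paragraph{Notation.}
We identify $\T$ with $[-\frac12,\frac12)$. For nonnegative functions, set
\[
S_t\varphi(x,v)=\varphi(x-tv_1,v),\qquad
\varrho_b[\varphi]=\int_{\R^3}e^{b|v|^2}\varphi\,dv,\qquad
\col\varphi\psi t=\int_0^t\!\!\iint\varphi\,L\psi\,dx\,dv\,ds.
\]
The form $\col\varphi\psi t$ is symmetric and counts the collisions between $\varphi$ and $\psi$. Given a solution $f$, put
\begin{align*}
\Lambda(s,t,x,v)&=\int_s^tLf(s',x-(t-s')v_1,v)\,ds',&
E\varphi(t)&=e^{-\Lambda(0,t)}S_t\varphi,\\
D\Sigma(t)&=\int_0^te^{-\Lambda(s,t)}S_{t-s}\Sigma(s)\,ds,&
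D_0\Sigma(t)&=\int_0^tS_{t-s}\Sigma(s)\,ds.
\end{align*}
Thus $D\Sigma\le D_0\Sigma$ for $\Sigma\ge0$. Pointwise inequalities hold for each $t$ and almost everywhere in the other variables.

\section{Construction of the layers}\label{sec:layers}

In Sections~\ref{sec:layers} and~\ref{sec:cascade} and in Appendix~\ref{app:estimates}, we fix $a,\beta,T>0$ with
\begin{equation}\label{eq:time}
64aT\le\sqrt\beta,
\end{equation}
and set $b(t)=\beta(2-t/T)$. Constants $C$ depend only on $a,\beta,T$. The integer $J$ is sufficiently large in terms of these three numbers.

\subsection{Initial data}

Let $m_j=(2/3)^j$, $V_0=1$ and $V_{j+1}=m_jV_j/100$. Define
\begin{equation}\label{eq:parameters}
\begin{gathered}
h_j=V_j^2,\qquad d_j=\frac{m_j}{h_j},\qquad \theta_j=V_j^6,\qquad W_j=j^2V_j,\qquad b_j=V_j^{-2},\\
t_j=\frac{400h_j}{V_{j+1}}=\frac{4\cdot10^4V_j}{m_j}.
\end{gathered}
\end{equation}
We have $\log(1/V_j)=j\log100+\frac12j(j-1)\log\frac32$. We use freely that $j^Nm_j\to0$ and $V_jm_j^{-N}\to0$ for every $N$. In particular, for $j\ge J$,
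\begin{equation}\label{eq:large}
\log\frac1{V_j}\le\frac{j^2}4,\qquad
W_{j+1}\le\frac{V_j}4,\qquad 2V_j\le W_j\le1,\qquad b_j\ge4\beta,\qquad t_j\le T.
\end{equation}

For a unit vector $\xi$, let $\mu_{j,\xi}(v)$ be the uniform probability density on the ball $B(V_j\xi,\theta_j)$. Set
\begin{equation}\label{eq:layers}
G_j=d_j\one_{\{h_j\le|x|\le2h_j\}}\mu_{j,e_2},\qquad
\widetilde G_j=d_j\one_{\{h_j\le|x|\le2h_j\}}\mu_{j,e_1},\qquad
G=\sum_{j\ge J}G_j.
\end{equation}

\begin{proposition}[Initial data]\label{prop:initial}
The functions $G_j$ and $\widetilde G_j$ have mass $2m_j$, and
\[
\mathcal N(G_j)=\mathcal N(\widetilde G_j)\le2e^{-j/6},\qquad
0\le H(G_j)=H(\widetilde G_j)\le10j^2m_j.
\]
The function $G$ has mass $6m_J$ and is supported in $\{|x|\le2h_J,\ |v|\le2V_J\}$. Moreover, $\mathcal N(G)\to0$ as $J\to\infty$.
\end{proposition}

\begin{proof}
On its support, each of $G_j,\widetilde G_j$ equals the same constant, which lies between $1$ and $V_j^{-20}\le e^{5j^2}$. The two bounds follow, since $\log\frac32-\frac{\sqrt5}{10}>\frac16$. The supports for different $j$ are disjoint, so $\mathcal N(G)=\sum_{j\ge J}\mathcal N(G_j)$.
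\end{proof}

We shall restart the equation at positive times, so we allow more general data. A \emph{$j$-layer} is a function $\gamma_j$ such that, for some $\xi\in\{e_1,e_2\}$,
\begin{equation}\label{eq:layer-def}
0\le\gamma_j(x,v)\le d_j\mu_{j,\xi}(v),\qquad\norm{\gamma_j}{L^1}\le2m_j.
\end{equation}
It is \emph{parallel} if $\xi=e_2$ and it is supported in $\{\frac34h_j\le|x|\le\frac52h_j\}$. A \emph{layered datum} is an admissible datum of the form
\begin{equation}\label{eq:layered}
f_0=F+\sum_{j=J}^n\gamma_j,\qquad F\ge0,\qquad
\varrho_{2\beta}[S_tF]\le a\quad(0\le t\le T),
\end{equation}
where $J\le n<\infty$ and each $\gamma_j$ is a $j$-layer.

\subsection{Decomposition by speed}

Let $f$ be any solution with a layered datum. The particles of the $j$th layer that have not collided are described by $g_j=E\gamma_j$. On the support of $g_j$ we have $e^{b_j|v|^2}\le3$. By \eqref{eq:layer-def} and \eqref{eq:balance},
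\begin{equation}\label{eq:g}
\varrho_0[g_j]\le d_j,\qquad\norm{g_j(t)}{L^1}\le2m_j,\qquad\col{g_j}fT\le2m_j.
\end{equation}
The majorant $d_j\mu_{j,\xi}$ of $g_j$ is independent of $x$, and relative speeds on its support are at most $2\theta_j$. Hence, by \eqref{eq:gain-mass},
\begin{equation}\label{eq:self}
\varrho_{b_j}[D_0Q^+(g_j,g_j)]\le18T\theta_jd_j^2\le m_j^2,\qquad
\col{g_j}{g_j}T\le4T\theta_jd_jm_j\le m_j^2.
\end{equation}

For nonnegative functions $p_J,\ldots,p_n,z$ on $[0,T]\times\T\times\R^3$, write
\[
y_j=g_j+p_j,\qquad y_{\ge j}=\sum_{i=j}^ny_i,\qquad y_{>j}=y_{\ge j}-y_j,\qquad y=y_{\ge J},\qquad u=y+z.
\]
Consider the map $(p,z)\mapsto(\widehat p,\widehat z)$ given by
\begin{equation}\label{eq:system}
\begin{aligned}
\widehat p_j&=D\bigl(\one_{\{|v|\le W_j\}}Q^+(y_j,y_j+2y_{>j})\bigr),\\
\widehat z&=EF+DQ^+(z,z+2y)+\sum_{j=J}^nD\bigl(\one_{\{|v|>W_j\}}Q^+(y_j,y_j+2y_{>j})\bigr).
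\end{aligned}
\end{equation}
A hat on any other quantity means that it is formed from $(\widehat p,\widehat z)$. Since $Q^+$ is symmetric and bilinear,
\begin{equation}\label{eq:picard}
\widehat u=Ef_0+DQ^+(u,u).
\end{equation}
The map \eqref{eq:system} preserves order, so its iterates starting from $(0,0)$ increase. Their limit is a fixed point by monotone convergence. By \eqref{eq:picard} and \eqref{eq:exponential}, every iterate satisfies $u\le f$. In every iterate, $y_{\ge j}$ is supported in $\{|v|\le W_j\}$.

Finally, set
\[
P_j=\varrho_{b_j}[p_j],\qquad R_j=\varrho_{b_j}[y_j],\qquad R_{\ge j}=\sum_{i=j}^nR_i,\qquad Z(t)=\varrho_{b(t)}[z(t)].
\]
Since $b_i$ increases with $i$, we have $\varrho_{b_j}[y_{\ge j}]\le R_{\ge j}$.

\subsection{Uniform estimates}

\begin{proposition}[Uniform estimates]\label{prop:structure}
Let $f$ be a solution with a layered datum, and let $(p,z)$ be the limit of the iteration above. Then $f=y+z$ on $[0,T]$, and for $J\le j\le n$,
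\begin{equation}\label{eq:structure}
P_j\le d_j,\qquad\norm{P_j(t)}{L^1(\T)}\le25m_j,\qquad
\int_0^T\!\!\int_\T P_jR_{\ge j}\le\frac{j^3m_j^2}{V_j},\qquad Z\le2a.
\end{equation}
Consequently,
\begin{equation}\label{eq:secondary}
\col{p_j}{y_{\ge j}}T\le2j^5m_j^2,
\end{equation}
and, with $C$ independent of $n$,
\begin{equation}\label{eq:uniform}
\sup_{0\le t\le T}\iint e^{\beta|v|^2}f(t)
+\int_0^T\!\!\iiint|v-v_*|e^{\beta(|v|^2+|v_*|^2)/2}ff_*\,dx\,dv\,dv_*\,dt\le C.
\end{equation}
\end{proposition}

\begin{proof}
We show by induction that all iterates satisfy \eqref{eq:structure}. This is clear for $(0,0)$. Suppose that it holds for an iterate $(p,z)$. The first two bounds and \eqref{eq:g} give
\begin{equation}\label{eq:R}
R_j\le4d_j,\qquad\norm{R_j(t)}{L^1(\T)}\le31m_j.
\end{equation}
Let $\Gamma$ be the operator \eqref{eq:Gamma}. By Lemma~\ref{lem:potential} and \eqref{eq:large},
\begin{equation}\label{eq:kappa}
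\Gamma R_{\ge j}\le C\sum_{i\ge j}m_i\log\frac1{h_i}\le Cj^2m_j.
\end{equation}
Expanding the source of $\widehat p_j$, we find
\begin{equation}\label{eq:expand}
Q^+(y_j,y_j+2y_{>j})\le Q^+(g_j,g_j)+2Q^+(g_j,y_{>j})+2Q^+(p_j,y_{\ge j}).
\end{equation}
On the support of $y_{>j}$ we have $|v|\le V_j/4$, and so $e^{b_j|v|^2}\le2$. Thus \eqref{eq:self} and \eqref{eq:gain-low} give
\begin{equation}\label{eq:Phi}
\widehat P_j\le m_j^2+2e^\beta\,\Gamma\Phi_j,\qquad
\Phi_j=6\varrho_0[g_j]\varrho_0[y_{>j}]+P_jR_{\ge j}.
\end{equation}
Since $\Phi_j\le7d_jR_{\ge j}$, \eqref{eq:kappa} yields
\[
\widehat P_j\le m_j^2+Cj^2m_jd_j\le d_j.
\]

Relative speeds within $y_{\ge j}$ are at most $2W_j$. By \eqref{eq:expand}, \eqref{eq:gain-mass}, \eqref{eq:g} and $y_{>j}\le f$,
\begin{align*}
\|\widehat P_j(t)\|_{L^1(\T)}
&\le m_j^2+12\col{g_j}{y_{>j}}T+4W_j\int_0^T\!\!\int_\T P_jR_{\ge j}\\
&\le m_j^2+24m_j+4j^5m_j^2\le25m_j.
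\end{align*}
The first two bounds in \eqref{eq:structure} now hold for the new iterate and all $j$. Hence \eqref{eq:R} and \eqref{eq:kappa} hold for $\widehat R_j$ and $\widehat R_{\ge j}$.

The relative speed between $g_j$ and $y_{>j}$ is at least $V_j/2$. Therefore
\[
\int_0^T\!\!\int_\T\Phi_j\le\frac{12}{V_j}\col{g_j}{y_{>j}}T+\frac{j^3m_j^2}{V_j}\le\frac{25m_j}{V_j}.
\]
We multiply \eqref{eq:Phi} by $\widehat R_{\ge j}$ and use the symmetry of $\Gamma$:
\[
\int_0^T\!\!\int_\T\widehat P_j\widehat R_{\ge j}
\le Cm_j^3+2e^\beta\int_0^T\!\!\int_\T\Phi_j\,\Gamma\widehat R_{\ge j}
\le\frac{Cj^2m_j^2}{V_j}\le\frac{j^3m_j^2}{V_j}.
\]

For the last bound, note that $b_jW_j^2=j^4$ and $d_j\le e^{j^2/2}$. By \eqref{eq:layered}, \eqref{eq:gain-top}, \eqref{eq:gain-high} and Lemma~\ref{lem:potential},
\begin{equation}\label{eq:Z}
\begin{aligned}
\widehat Z&\le a+\Gamma\bigl(Z^2+2ZR_{\ge J}\bigr)+2\sum_{j=J}^ne^{-j^4/2}\,\Gamma(R_jR_{\ge j})\\
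&\le a+\frac{32a^2T}{\sqrt\beta}+CJ^2m_J+C\sum_{j\ge J}e^{-j^4/2}d_j\le2a,
\end{aligned}
\end{equation}
where we used \eqref{eq:time}. This closes the induction. The limit satisfies \eqref{eq:structure}, \eqref{eq:R} and \eqref{eq:kappa} by monotone convergence.

We next identify the limit. We know that $u=y+z\le f$ and $u=Ef_0+DQ^+(u,u)$. Also $\varrho_\beta[u]$ is bounded, because $n$ is finite. Let $\phi=1+|v|^2$. By \eqref{eq:balance} and conservation of mass and energy in collisions,
\[
\iint\phi u(t)+\int_0^t\!\!\iint\phi u\,Lf=\iint\phi f_0+\int_0^t\!\!\iint\phi u\,Lu,
\]
and every term is finite. Since $\iint\phi f(t)\le\iint\phi f_0$ by \eqref{eq:ineq}, we obtain
\[
\iint\phi(f-u)(t)\le\int_0^t\!\!\iint\phi u\,L(f-u)\le C_n\int_0^t\!\!\iint\phi(f-u).
\]
Gronwall's lemma gives $u=f$. The constant $C_n$ plays no further role.

Estimate \eqref{eq:secondary} is the third bound in \eqref{eq:structure} multiplied by $2W_j$. The first term in \eqref{eq:uniform} is bounded by \eqref{eq:R} and $Z\le2a$. For the second, we use $ff_*\le yy_*+zf_*+fz_*$. The terms containing $z$ contribute at most $C\int_0^T\!\int Z\varrho_\beta[f]\le C$. Finally, $y$ is supported in $\{|v|\le1\}$, and
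\[
\col yyT\le2\sum_{j=J}^n\bigl(\col{g_j}fT+\col{p_j}{y_{\ge j}}T\bigr)\le C.\qedhere
\]
\end{proof}

\section{Construction of the cascade}\label{sec:cascade}

We keep the notation of Proposition~\ref{prop:structure}. If $\gamma_j$ is parallel, then $T\theta_j\le h_j/4$ shows that
\begin{equation}\label{eq:support}
S_t\gamma_j\text{ and }g_j(t)\text{ are supported in }\{\tfrac12h_j\le|x|\le3h_j\},\qquad0\le t\le T.
\end{equation}
These sets are disjoint for different $j$. We detect the cascade through the mass in
\[
\mathcal O_j=\{(x,v):|x|\le V_j,\ |v_1|\ge V_j/100,\ |v|\le2V_j\}.
\]

\subsection{Parallel layers}

\begin{proposition}[No reaction without a seed]\label{prop:quiet}
Let $f$ be a solution with a layered datum in which all layers are parallel. Set $r=f-\sum_{j=J}^ng_j\ge0$. Then, for $0\le\tau\le t\le T$,
\begin{equation}\label{eq:quiet}
\varrho_\beta[S_{t-\tau}r(\tau)]\le2a,\qquad
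\tfrac34S_t\gamma_j\le g_j(t)\le S_t\gamma_j\quad(J\le j\le n),
\end{equation}
and
\begin{equation}\label{eq:quiet-O}
\iint_{\mathcal O_j}f(t)\le\frac{m_j}{12},\qquad j\ge J.
\end{equation}
\end{proposition}

\begin{proof}
Let $g=\sum_jg_j$. By \eqref{eq:support}, $Q^+(g,g)=\sum_jQ^+(g_j,g_j)$. Write the iterates in \eqref{eq:picard} as $g+r_\ell$. Then $r_0=0$, $r_\ell\uparrow r$, and
\[
r_{\ell+1}(t)\le\bar r_\ell(t):=S_tF+D_0Q^+(g+r_\ell,g+r_\ell)(t).
\]
Suppose that $\varrho_{b(t)}[r_\ell(t)]\le2a$ on $[0,T]$. As in \eqref{eq:Z}, estimates \eqref{eq:gain-top}, \eqref{eq:kappa} and \eqref{eq:self} give
\[
\varrho_{b(t)}[\bar r_\ell(t)]\le a+\frac{32a^2T}{\sqrt\beta}+CJ^2m_J+\sum_{j\ge J}m_j^2\le2a.
\]
By induction this holds for all $\ell$. Since $S_{t-\tau}r_{\ell+1}(\tau)\le\bar r_\ell(t)$, the first bound in \eqref{eq:quiet} follows.

On the support of $S_t\gamma_j$ we have
\[
Lf=Lg_j+Lr\le2\theta_jd_j+2a(W_j+\beta^{-1/2})\le\frac1{4T},
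\]
by \eqref{eq:time}. This gives the second bound, because $e^{-1/4}\ge\frac34$.

Every $g_i$ vanishes on $\mathcal O_j$. Indeed, on its support $|v_1|\le\theta_i<V_j/100$ if $i\ge j$, and $|v|>2V_j$ if $i<j$. Hence $\iint_{\mathcal O_j}f(t)=\iint_{\mathcal O_j}r(t)\le4aV_j\le m_j/12$.
\end{proof}

\subsection{One transverse layer}

\begin{proposition}[Chain reaction]\label{prop:cascade}
Let $f$ be a solution with a layered datum in which $\gamma_n=\widetilde G_n$. Suppose that each $\gamma_j$ with $J\le j<n$ is parallel and has mass at least $\frac34m_j$ in each of the sets $\{x>0\}$ and $\{x<0\}$. Then
\begin{equation}\label{eq:cascade-O}
\iint_{\mathcal O_j}f(t_j)\ge\frac{m_j}3,\qquad J\le j<n.
\end{equation}
\end{proposition}

\begin{proof}
We first collect the negligible collisions. For $|v|\le W_j$, \eqref{eq:structure} and \eqref{eq:R} give
\[
L(f-y_{\ge j})=Lz+\sum_{i=J}^{j-1}Ly_i\le C+\sum_{i=J}^{j-1}\frac{8i^2m_i}{V_i}\le C+\frac{Cj^2m_j}{V_{j-1}}.
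\]
By \eqref{eq:parameters}, the right-hand side is at most $Cj^2m_j/t_j$. The mass of $y_{\ge j}(t)$ is at most $Cm_j$. Together with \eqref{eq:self} and \eqref{eq:secondary}, this yields
\begin{equation}\label{eq:negligible}
\col{y_{\ge j}}{f-y_{\ge j}}{t_j}+\col{p_j}{y_{\ge j}}T+\col{g_j}{g_j}T\le C\eta_j,
\qquad\eta_j=j^5m_j^2,
\end{equation}
for $J\le j\le n$.

For $J\le j<n$, define
\[
N_j=\col{g_j}{y_{>j}}{t_j},\qquad
\Sigma_j=2\,\one_{\{t\le t_j\}}\one_{\{|v_1|\ge V_j/100\}}Q^+(g_j,y_{>j}),\qquad
\zeta_j=D\Sigma_j,
\]
and let $M_j$ be the integral of $\Sigma_j$ in $(t,x,v)$. For $j=n$, set $\zeta_n=g_n$ and $M_n=2m_n$. In both cases $\zeta_j$ consists of particles of total mass $M_j$, emitted at points $(s,x,v)$ with
\begin{equation}\label{eq:emission}
0\le s\le t_j,\qquad|x|\le3h_j,\qquad V_j/100\le|v_1|\le|v|\le2V_j,
\end{equation}
and then absorbed at the rate $Lf$. For $j<n$, \eqref{eq:system} shows that $\zeta_j\le p_j$. By \eqref{eq:archimedes}, a collision with $|v-v_*|\ge V_j/2$ gives $|v_1'|<V_j/100$ with probability at most $1/25$. Hence
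\begin{equation}\label{eq:doubling}
M_j\ge\tfrac{48}{25}N_j,\qquad J\le j<n.
\end{equation}

We prove by downward induction that
\begin{equation}\label{eq:induction}
M_j\ge\tfrac38m_j,\qquad J\le j\le n.
\end{equation}
This holds for $j=n$. Let $j<n$ and assume that $M_{j+1}\ge\frac38m_{j+1}=\frac14m_j$. By \eqref{eq:doubling}, it is enough to show that $N_j\ge m_j/5$. Suppose instead that $N_j<m_j/5$.

We use the splitting
\[
f=g_j+p_j+y_{>j}+(f-y_{\ge j}).
\]
By \eqref{eq:negligible},
\[
\col{g_j}f{t_j}\le N_j+C\eta_j\le m_j/4.
\]
By \eqref{eq:balance}, $g_j(t_j)$ therefore has mass at least $m_j/2$ on each side of $x=0$.

Next, \eqref{eq:negligible} with index $j+1$ gives $\col{\zeta_{j+1}}{y_{>j}}T\le C\eta_j$. If $j+1<n$, this uses $\zeta_{j+1}\le p_{j+1}$. If $j+1=n$, the left-hand side equals $\col{g_n}{g_n}T+\col{p_n}{g_n}T$. Since $\zeta_{j+1}\le y_{>j}$, the same splitting and \eqref{eq:negligible} with index $j$ give
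\begin{equation}\label{eq:upper}
\col{\zeta_{j+1}}f{t_j}\le\col{\zeta_{j+1}}{g_j}{t_j}+C\eta_j\le N_j+C\eta_j.
\end{equation}

We now show that almost all of $\zeta_{j+1}$ is absorbed by time $t_j$. Let $(s,x,v)$ satisfy \eqref{eq:emission} with index $j+1$, and put $X(t)=x+(t-s)v_1$. We may assume that $v_1>0$, since the other case is symmetric. The function $g_j$ does not increase along its characteristics. Thus, for $v_*\in B(V_je_2,\theta_j)$ and $s\le t\le t_j$,
\[
g_j(t,X(t),v_*)\ge g_j(t_j,Y(t),v_*),\qquad Y(t)=X(t)+(t_j-t)v_{*1}.
\]
The map $Y$ is affine, with slope $0<v_1-v_{*1}\le3V_{j+1}$. Since $t_{j+1}/t_j$ and $h_{j+1}/h_j$ tend to zero,
\[
|Y(s)|\le3h_{j+1}+t_j\theta_j<\frac{h_j}2,\qquad
Y(t_j)\ge4h_j\Bigl(1-\frac{t_{j+1}}{t_j}\Bigr)-3h_{j+1}>3h_j.
\]
So $Y$ sweeps across the whole positive part of the set in \eqref{eq:support}. We use $|v-v_*|\ge V_j/2$ and change variables from $t$ to $Y$. For almost every such characteristic, this gives
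\[
\int_s^{t_j}Lf(t,X(t),v)\,dt
\ge\frac{V_j}{6V_{j+1}}\iint_{\{x>0\}}g_j(t_j)
\ge\frac{m_jV_j}{12V_{j+1}}>8.
\]
Hence $\norm{\zeta_{j+1}(t_j)}{L^1}\le e^{-8}M_{j+1}$. By \eqref{eq:balance} and \eqref{eq:upper},
\[
N_j\ge(1-e^{-8})M_{j+1}-C\eta_j\ge\tfrac{99}{400}m_j-Cj^5m_j^2>\tfrac15m_j.
\]
This contradiction proves \eqref{eq:induction}.

Finally, let $j<n$. Since $3h_j+2V_jt_j\le V_j$, \eqref{eq:emission} shows that $\zeta_j(t_j)$ is supported in $\mathcal O_j$. Since $\zeta_j\le p_j$, \eqref{eq:negligible} gives $\col{\zeta_j}f{t_j}\le C\eta_j$. Therefore
\[
\iint_{\mathcal O_j}f(t_j)\ge\norm{\zeta_j(t_j)}{L^1}=M_j-\col{\zeta_j}f{t_j}\ge\tfrac38m_j-C\eta_j\ge\tfrac13m_j.\qedhere
\]
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Non-uniqueness and density}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Sections~\ref{sec:layers} and~\ref{sec:cascade} with the triple $(a,\beta,T)$ replaced by
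\begin{equation}\label{eq:triples}
(A,\alpha/2,2T)\qquad\text{and}\qquad(2A,\alpha/4,T).
\end{equation}
Both triples satisfy \eqref{eq:time}. Choose $J$ large enough for both, and so that $G$ in \eqref{eq:layers} has the required support and $\mathcal N(G)<\varepsilon$. The datum $F+G$ is admissible by Proposition~\ref{prop:initial} and \eqref{eq:entropy-sum}.

We begin with $\bar f$. The data $F+\sum_{j=J}^nG_j$ are layered for the first triple, and all their layers are parallel. They increase to $F+G$, so their energies and entropies converge by \eqref{eq:entropy-dom} and dominated convergence. Let $f_n$ be solutions with these data. By Proposition~\ref{prop:DL}, a subsequence converges in $C([0,T'];L^1)$, for every $T'$, to a solution $\bar f$ with datum $F+G$. The bounds \eqref{eq:uniform} and \eqref{eq:quiet-O} pass to the limit by Fatou's lemma. In particular,
\begin{equation}\label{eq:bar-O}
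\iint_{\mathcal O_j}\bar f(t)\le\frac{m_j}{12},\qquad0\le t\le2T,\quad j\ge J.
\end{equation}

Fix $0\le\tau<T$. The functions $S_\tau G_j$ have disjoint supports, so
\[
\bar f(\tau)=F^\tau+\sum_{j\ge J}\gamma_j^\tau,\qquad
F^\tau=(\bar f(\tau)-S_\tau G)_+,\qquad
\gamma_j^\tau=\min\{\bar f(\tau),S_\tau G_j\}.
\]
The function $(f_n(\tau)-S_\tau G)_+$ is bounded by the remainder $r(\tau)$ of Proposition~\ref{prop:quiet} for $f_n$. Thus \eqref{eq:quiet} and Fatou's lemma give
\[
\varrho_{\alpha/2}[S_tF^\tau]\le2A\quad(0\le t\le T),\qquad
\tfrac34S_\tau G_j\le\gamma_j^\tau\le S_\tau G_j.
\]
It follows that the data
\[
f_{0,n}^\tau=F^\tau+\sum_{j=J}^{n-1}\gamma_j^\tau+\widetilde G_n
\]
satisfy the hypotheses of Proposition~\ref{prop:cascade} for the second triple in \eqref{eq:triples}.

The functions $f_{0,n}^\tau-\widetilde G_n$ increase to $\bar f(\tau)$, and the mass, energy and entropy of $\widetilde G_n$ tend to zero. By \eqref{eq:entropy-dom}, \eqref{eq:entropy-sum} and the Cauchy--Schwarz inequality,
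\[
\iint(1+|v|^2)|f_{0,n}^\tau-\bar f(\tau)|\longrightarrow0,\qquad H(f_{0,n}^\tau)\longrightarrow H(\bar f(\tau)).
\]
By Proposition~\ref{prop:DL}, a subsequence of the corresponding solutions converges to a solution $w^\tau$ with datum $\bar f(\tau)$. It satisfies \eqref{eq:uniform} with $\beta=\alpha/4$, and \eqref{eq:cascade-O} for every $j\ge J$. Define
\[
f^\tau(t)=\bar f(t)\quad(t\le\tau),\qquad f^\tau(t)=w^\tau(t-\tau)\quad(t\ge\tau).
\]
This function is continuous in $L^1$, so the renormalized equation holds across $t=\tau$. The inequalities \eqref{eq:ineq} for the two pieces combine to give those for $f^\tau$. Thus $f^\tau$ is a solution with datum $F+G$. By \eqref{eq:cascade-O} and \eqref{eq:bar-O},
\[
\norm{f^\tau(\tau+t_j)-\bar f(\tau+t_j)}{L^1}\ge\frac{m_j}3-\frac{m_j}{12}=\frac{m_j}4,\qquad j\ge J.
\]
Since $t_j\downarrow0$, this proves (i).

Estimates \eqref{eq:uniform} and \eqref{eq:gain-mass} give \eqref{eq:class} for $\bar f$ and $f^\tau$. Both collision terms are then integrable, and \eqref{eq:exponential} implies \eqref{eq:B} in distributions on $[0,T]$. The Gaussian weight allows us to test with $\chi(t,x)\psi(v)$, where $\chi$ is smooth and $\psi\in\{1,v_1,v_2,v_3,|v|^2\}$. The collision terms cancel by \eqref{eq:weak}. This proves (ii).
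\end{proof}

We now justify the first remark after the theorems. Any admissible datum is a limit in $L^1((1+|v|^2)\,dx\,dv)$ of bounded, compactly supported data $F$. Theorem~\ref{thm:main} applies to each of them, which gives the density. If $F$ is a global Maxwellian, then $F$ is bounded below on $\{|v|\le1\}$, and
\[
\iint\Bigl((F+G)\log\frac{F+G}F-G\Bigr)\le\iint G\log\Bigl(1+\frac GF\Bigr)\le C_F\,\mathcal N(G).
\]

\subsection{Instability}

\begin{proof}[Proof of Theorem~\ref{thm:instability}]
Take $F=0$, $\beta=1$ and $a=1/(64T)$. For $n>J$, set
\[
f_{0,n}=\sum_{j=J}^nG_j,\qquad\widetilde f_{0,n}=\sum_{j=J}^{n-1}G_j+\widetilde G_n,\qquad\mu=6m_J,\qquad t_*=t_J.
\]
For large $J$, Proposition~\ref{prop:initial} gives the stated bounds on the data, and $\|f_{0,n}-\widetilde f_{0,n}\|_{L^1}\le4m_n$. By Propositions~\ref{prop:quiet} and~\ref{prop:cascade},
\[
\|f_n(t_J)-\widetilde f_n(t_J)\|_{L^1}\ge\frac{m_J}4=\frac\mu{24}.
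\]

Uniqueness follows from a standard argument. Let $f$ and $\widetilde f$ be two solutions with the same layered datum. Proposition~\ref{prop:structure} gives $\varrho_\beta[f+\widetilde f]\le C_n$ on $[0,T]$. The difference $\delta=|f-\widetilde f|$ satisfies
\[
(\partial_t+v_1\partial_x)\delta\le Q^+(\delta,f+\widetilde f)+\widetilde f\,L\delta.
\]
With $\omega=e^{b(t)|v|^2/4}$, \eqref{eq:gain-mass} yields
\[
\frac d{dt}\iint\omega\delta\le\iint\Bigl(C_n'(1+|v|)-\frac\beta{4T}|v|^2\Bigr)\omega\delta\le C_n''\iint\omega\delta.
\]
Hence $\delta=0$ on $[0,T]$.
\end{proof}

\appendix
\section{Renormalized solutions}\label{app:DL}

The following proposition contains all the results that we use without proof.

\begin{proposition}[DiPerna--Lions, Lions]\label{prop:DL}
\leavevmode
\begin{enumerate}
\item[\rm(i)] Every admissible datum on $\T\times\R^3$ has a solution.
\item[\rm(ii)] If $f$ is a solution, then along almost every characteristic $Lf$ is locally integrable and
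\begin{equation}\label{eq:exponential}
f=Ef_0+DQ^+(f,f).
\end{equation}
\item[\rm(iii)] Let $f_{0,n}$ and $f_0$ be admissible, with $f_{0,n}\to f_0$ in $L^1((1+|v|^2)\,dx\,dv)$ and $H(f_{0,n})\to H(f_0)$. Let $f_n$ be solutions with data $f_{0,n}$. Then a subsequence converges in $C([0,T'];L^1)$, for every $T'<\infty$, to a solution with datum $f_0$.
\end{enumerate}
\end{proposition}

Existence, the exponential form \eqref{eq:exponential} and weak stability are proved in~\cite{DL89}; see also~\cite[Section 5.3]{CIP}. The entropy inequality is proved in~\cite{DL91}, and the strong convergence in~\cite{Lions}. We use the standard periodic versions, which have the same proofs; see~\cite{BGL} for the setting on the torus. The approximation scheme of~\cite{DL89} commutes with translations in space. It therefore produces solutions independent of $x_2,x_3$ from data with this property.

For integrable $\varphi,\Sigma\ge0$, the function $w=E\varphi+D\Sigma$ solves $(\partial_t+v_1\partial_x)w+w\,Lf=\Sigma$ along almost every characteristic. Integration gives
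\begin{equation}\label{eq:balance}
\norm{w(t)}{L^1}+\col wft=\norm\varphi{L^1}+\int_0^t\norm{\Sigma(s)}{L^1}\,ds.
\end{equation}
The operators $E$ and $D$ commute with multiplication by functions of $v$, so a velocity weight may be inserted in \eqref{eq:balance}.

We also use two elementary inequalities for numbers $u,w\ge0$:
\begin{gather}
u|\log u|\le u\log_+u+|v|^2u+e^{-|v|^2/2},\label{eq:entropy-dom}\\
0\le(u+w)\log(u+w)-u\log u-w\log w\le2\sqrt{uw}.\label{eq:entropy-sum}
\end{gather}
For the first, distinguish the cases $u\ge e^{-|v|^2}$ and $u<e^{-|v|^2}$. The second follows from $\log(1+s)\le\sqrt s$.

\section{Collision and transport estimates}\label{app:estimates}

The exchange of pre- and post-collisional variables gives, for nonnegative functions,
\begin{equation}\label{eq:weak}
\int Q^+(\varphi,\psi)\chi\,dv=\iiint|v-v_*|\varphi(v)\psi(v_*)\chi(v')\,d\sigma\,dv\,dv_*.
\end{equation}
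In particular, $Q^+$ is symmetric. Since $|v'|^2\le|v|^2+|v_*|^2$, for $b\ge0$ we have
\begin{equation}\label{eq:gain-mass}
\varrho_b[Q^+(\varphi,\psi)]\le\iint|v-v_*|e^{b(|v|^2+|v_*|^2)}\varphi(v)\psi(v_*)\,dv\,dv_*.
\end{equation}
The coordinate $\sigma_1$ is uniformly distributed on $[-1,1]$. Hence, for $\chi\ge0$ on $\R$,
\begin{equation}\label{eq:archimedes}
|v-v_*|\int_{\mathbb S^2}\chi(v_1')\,d\sigma
=\int_{|2w-v_1-v_{*1}|\le|v-v_*|}\chi(w)\,dw\le\int_\R\chi(w)\,dw.
\end{equation}

For $\phi\ge0$ on $[0,T]\times\T$, define
\begin{equation}\label{eq:Gamma}
\Gamma\phi(t,x)=\int_0^T\!\!\int_\R e^{-\beta|t-s|w^2/T}\phi(s,x-(t-s)w)\,dw\,ds.
\end{equation}
A translation in $x$ shows that $\Gamma$ is symmetric: $\iint\phi_1\Gamma\phi_2=\iint\phi_2\Gamma\phi_1$.

\begin{lemma}[Gain estimates]\label{lem:gain}
Let $\varphi,\psi\ge0$ on $[0,T]\times\T\times\R^3$, and let $c,W\ge0$. Then
\begin{align}
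\varrho_c\bigl[D_0\bigl(\one_{\{|v|\le1\}}Q^+(\varphi,\psi)\bigr)\bigr]&\le e^\beta\,\Gamma\bigl(\varrho_c[\varphi]\varrho_c[\psi]\bigr),\label{eq:gain-low}\\
\varrho_{b(\cdot)}\bigl[D_0Q^+(\varphi,\psi)\bigr]&\le\Gamma\bigl(\varrho_{b(\cdot)}[\varphi]\varrho_{b(\cdot)}[\psi]\bigr).\label{eq:gain-top}
\end{align}
If $c\ge4\beta$, then also
\begin{equation}\label{eq:gain-high}
\varrho_{b(\cdot)}\bigl[D_0\bigl(\one_{\{|v|>W\}}Q^+(\varphi,\psi)\bigr)\bigr]\le e^{-cW^2/2}\,\Gamma\bigl(\varrho_c[\varphi]\varrho_c[\psi]\bigr).
\end{equation}
\end{lemma}

\begin{proof}
We test \eqref{eq:weak} with $e^{c|v|^2}\chi(v_1)$ and apply \eqref{eq:archimedes}. For each $(s,x)$ and almost every $v_1$, this gives
\begin{equation}\label{eq:marginal}
\int_{\R^2}e^{c|v|^2}Q^+(\varphi,\psi)(s,x,v)\,dv_2\,dv_3\le\bigl(\varrho_c[\varphi]\varrho_c[\psi]\bigr)(s,x).
\end{equation}
For fixed $t$, the map $(s,x,v_1)\mapsto(s,x-(t-s)v_1,v_1)$ preserves measure. We may therefore insert \eqref{eq:marginal} into the definition of $D_0$. Put $k=e^{-\beta(t-s)v_1^2/T}$ for $0\le s\le t\le T$. The three estimates follow, in order, from
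\[
\one_{\{|v|\le1\}}\le e^\beta k,\qquad
e^{b(t)|v|^2}\le k\,e^{b(s)|v|^2},\qquad
\one_{\{|v|>W\}}e^{b(t)|v|^2}\le k\,e^{-cW^2/2}e^{c|v|^2}.
\]
In the second case we take $c=b(s)$ in \eqref{eq:marginal}. In the third we use $b(s)\le2\beta\le c/2$.
\end{proof}

\begin{lemma}[Potential of a thin layer]\label{lem:potential}
We have $\Gamma1\le8T/\sqrt\beta$. Let $0<h\le\frac12$, and suppose that $0\le\phi\le m/h$ and $\norm{\phi(s)}{L^1(\T)}\le m$ for all $s$. Then
\[
\Gamma\phi\le Cm\log(1/h).
\]
\end{lemma}

\begin{proof}
Let $q=|t-s|$, $k_q(w)=e^{-\beta qw^2/T}$ and $c_q=\int k_q=(\pi T/(\beta q))^{1/2}$. Then
\[
\Gamma1\le2\int_0^Tc_q\,dq=4T\sqrt{\pi/\beta}\le8T/\sqrt\beta.
\]
The function $k_q$ is unimodal and bounded by one. Thus $\sum_{\ell\in\mathbb Z}k_q((x+\ell)/q)\le1+qc_q$ for every $x$. Using either the $L^\infty$ or the $L^1$ bound on $\phi$, we obtain
\[
\int_\R k_q(w)\phi(s,x-(t-s)w)\,dw\le m\min\Bigl\{\frac{c_q}h,\ \frac1q+c_q\Bigr\}.
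\]
We integrate the first bound over $q\le h^2$ and the second over $h^2\le q\le T$. The contributions are at most $Cm$ and $Cm\log(1/h)$, respectively.
\end{proof}

\end{document}
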